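\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,times}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Per}{\operatorname{Per}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\title{Proper embeddings of $\R^n$ in $\R^{n+1}$\\ with nonzero constant mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every sufficiently large $n$ we construct a complete, properly embedded hypersurface in $\R^{n+1}$ that has nonzero constant mean curvature and is diffeomorphic to $\R^n$. Hence neither the Meeks--Tinaglia theorem on embedded constant mean curvature planes nor their radius estimate extends to high dimensions.

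\vspace{.3cm}
\noindent{\it Mathematics Subject Classification:} Primary 53A10, Secondary 49Q05, 53C42

\noindent{\it Key words and phrases:} Constant mean curvature, embedded hypersurface, radius estimate, Helmholtz equation.
\end{abstract}

\section{Introduction.}

A classical problem asks which manifolds occur as complete embedded hypersurfaces of nonzero constant mean curvature in $\R^{n+1}$. Among compact manifolds, Alexandrov's theorem~\cite{al} leaves only the sphere. Among noncompact ones, the first to consider is $\R^n$ itself. For $n=2$ it does not occur. Meeks~\cite{me} proved this for proper embeddings in 1988, and Meeks and Tinaglia~\cite{mt} removed the properness hypothesis, so that the round sphere is the only simply-connected example in $\R^3$. We show that in high dimensions the answer is the opposite one.

\begin{theorem}\label{main}
There is an $n_0$ such that for every $n\ge n_0$ there exists a complete, properly embedded hypersurface in $\R^{n+1}$ that has nonzero constant mean curvature and is diffeomorphic to $\R^n$.
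\end{theorem}

Meeks and Tinaglia derive their theorem from a radius estimate: in a compact embedded disk of mean curvature $H>0$ in $\R^3$, every point lies within a universal multiple of $1/H$ of the boundary. Exhausting the hypersurface of Theorem~\ref{main} by balls gives the next result.

\begin{corollary}[Failure of radius estimates]
For $n\ge n_0$ and any $R>0$, there is an embedded hypersurface of mean curvature one in $\R^{n+1}$ that is diffeomorphic to a closed ball and contains a point at extrinsic, and hence intrinsic, distance at least $R$ from its boundary.
\end{corollary}

Our example is a cylinder $\mathbb S^1\times\R^{n-1}$ through which a half-infinite tunnel has been drilled. To describe it, write points of $\R^{n+1}$ as $(x,y,z)\in\R^2\times\R^q\times\R$, where $q=n-2$, and put
\[
\rho=|x|,\qquad r=|y|,\qquad \nu=\tfrac q2-1 .
\]
For us the mean curvature $H$ of the boundary of an open set is the divergence of its outward unit normal. Thus the boundary of $Z=\{\rho<1\}$ has $H=1$.

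\begin{theorem}[Structure of the example]\label{structure}
For $n$ large there is a smooth, properly embedded, $O(2)\times O(q)$-invariant hypersurface $M\subset\R^{n+1}$ with $H=1$ and bounded second fundamental form such that:
\begin{enumerate}[1.]
\item $M\cap\{r>\nu-2\}$ is a graph $\rho^2=1-u(r,z)$ over $\partial Z\cap\{r>\nu-2\}$, and $u\to0$ uniformly in $z$ as $r\to\infty$.
\item $M\cap\{r<\nu\}$ is a graph $z=F(x,y)$ over a domain diffeomorphic to $\R^n$.
\end{enumerate}
\end{theorem}

Item~1 shows that $M$ is diffeomorphic to $M\cap\{r<\nu\}$, so Theorem~\ref{main} follows from item~2. Our proof does not give a numerical value for $n_0$.

When $n\geq 3$, simple connectivity alone cannot single out the sphere, because of the cylinder $\mathbb S^2\times\R^{n-2}$. The known embedded examples include such products, the invariant hypersurfaces of Hsiang~\cite{hs} and Hsiang--Huynh~\cite{hh}, and the hypersurfaces with Delaunay ends of Breiner and Kapouleas~\cite{bk}. All of these have nontrivial homology, and to our knowledge Theorem~\ref{main} gives the first contractible example. In the minimal setting, Aryan and McWeeney~\cite{am} recently constructed complete embedded nonproper hypersurfaces for all $n\ge3$.

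The closest predecessor of our construction is the entire minimal graph of Bombieri, De Giorgi and Giusti~\cite{bdg}, whose level sets pass monotonically from one side of the Simons cone to the other. In the tube $\{r<\nu\}$, the slices of $M$ pass in the same way between two hypersurfaces of Hsiang's type. These are diffeomorphic to $\mathbb S^1\times\R^q$ for $z\to-\infty$ and to $\R^2\times\mathbb S^{q-1}$ for $z\to+\infty$. The large factor $O(q)$ creates a drift that makes the cylinder stable in this tube, much as in elliptic regularization~\cite{il}, and there we obtain $M$ by minimization.

Outside the tube the cylinder is unstable, and $u$ is a small oscillating solution of a nonlinear Helmholtz equation. As in work of Guti\'errez~\cite{gu} on semilinear equations, we obtain it by perturbing a solution of the linear equation.

The main difficulty is to join the two parts. We control the regularity and topology of the minimizer through monotonicity in $z$, and the waves returning from the exterior can destroy this monotonicity. However, the exterior problem is underdetermined: the low frequencies of $u$ along $\{r=\nu\}$ may be prescribed freely. We choose them, inside the fixed point argument, so as to dominate the returning waves. The argument then needs only a bound on the total variation in $z$ of the minimizer, and monotonicity itself provides that bound.

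Sections~\ref{sec:int} and~\ref{sec:ext} treat the interior and exterior problems. In Section~\ref{sec:match} we match their solutions, and in Section~\ref{sec:top} we determine the topology.

\section{Preliminaries.}

Throughout, $\nu$ is large, and $C,c$ denote positive constants that do not depend on $\nu$. All functions of $(y,z)$ depend only on $(r,z)$. For such a function $u$ let
\[
\Omega(u)=\{\rho^2<1-u\},\qquad W=(4-4u+|\nabla u|^2)^{1/2}.
\]
Differentiating the defining function $\rho^2+u$ shows that the mean curvature of $\partial\Omega(u)$ satisfies
\begin{equation}\label{eq}
W(H-1)=Lu-N(u),
\end{equation}
where
\[
L=\Delta+1=\partial_r^2+\frac{2\nu+1}{r}\partial_r+\partial_z^2+1,\qquad
N(u)=W-2+u+\frac{\nabla^2u(\nabla u,\nabla u)-2|\nabla u|^2}{W^2}.
\]
The term $N$ is a smooth function of $u$ and of its first and second derivatives in $(r,z)$. It does not depend on $\nu$ and vanishes to second order at $0$. For $r\ge\nu/4$ the coefficients of $L$ and their derivatives are bounded independently of $\nu$, so elliptic estimates on unit squares of the $(r,z)$-plane are uniform there.

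For $Q_{r,i}=[r,r+1]\times[i,i+1]$, $i\in\mathbb Z$, we use the norms
\[
\|u\|_{k,r}=\sup_i\|u\|_{C^{k,1/2}(Q_{r,i})}+\sum_i\|u_z\|_{C^{k,1/2}(Q_{r,i})}.
\]
If $\|u\|_{2,r}\le c$, then
\begin{equation}\label{quad}
\|N(u)\|_{0,r}\le C\|u\|_{2,r}^2 .
\end{equation}

With the usual notation for Bessel functions, define
\[
j(r)=\Gamma(\nu+1)(2/r)^\nu J_\nu(r),\qquad \ve=j(\nu),\qquad \omega(r)=(\nu/r)^\nu .
\]
Then $Lj=0$ and $j(0)=1$.

\begin{lemma}\label{bessel}
\begin{enumerate}[1.]
\item $|J_\nu|,|J_\nu'|\le1$. Moreover $J_\nu,J_\nu'>0$ on $(0,\nu+2]$, and $J_\nu\ge c\nu^{-1/3}$ on $[\nu-1,\nu]$.
\item On $[0,\nu+2]$ we have $0<j\le e^{-r^2/(4\nu+4)}$, $0\le -j'\le j$ and $|j''|\le j$. Also $(2/e)^\nu\le\ve\le e^{-\nu/5}$, and $j\le\ve\omega$ on $(0,\nu]$.
\item $|Y_\mu(t)|\le C$ for $t\ge\mu\ge1$. For $0<a\le b$,
\[
|J_\nu(a)Y_\nu(b)|\le C,\qquad I_\nu(a)K_\nu(b)\le\min\{1/(2\nu),1/(2b)\}.
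\]
\end{enumerate}
\end{lemma}

\begin{proof}
Item~1 and the bound on $Y_\mu$ are classical; see Chapters VIII, XIII and XV of~\cite{wa}. If $t_k$ are the positive zeros of $J_\nu$, then $j=\prod(1-r^2/t_k^2)$ and $\sum t_k^{-2}=1/(4\nu+4)$. This gives the Gaussian bound and shows that $-j'/(rj)$ is positive and increasing. Since $J_\nu'(\nu+2)>0$,
\[
0<-j'/(rj)\le\nu/(\nu+2)^2\quad\text{on }(0,\nu+2].
\]
This inequality and $Lj=0$ bound $j'$ and $j''$. The rest of item~2 follows from item~1 and Stirling's formula.

For $b\ge\nu$ the bound on $J_\nu(a)Y_\nu(b)$ is now clear. For $b\le\nu$ the last display gives $bJ_\nu'(b)\ge J_\nu(b)$. As $Y_\nu<0<Y_\nu'$ on $(0,\nu]$, the Wronskian identity yields $J_\nu(a)|Y_\nu(b)|\le bJ_\nu'(b)|Y_\nu(b)|\le2/\pi$.

Finally, $I_\nu$ is increasing. The functions $I_\nu(b)K_\nu(b)$ and $bI_\nu(b)K_\nu(b)$ are the diagonal values of the Green's functions of $-\partial_t^2+\nu^2+e^{2t}$, with $t=\log b$, and of $-\partial_b^2+1+(\nu^2-\frac14)b^{-2}$. Comparison with $-\partial^2+\nu^2$ and $-\partial^2+1$ bounds them by $1/(2\nu)$ and $1/2$.
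\end{proof}

We next recall some facts on sets of finite perimeter. We identify such a set with the representative whose boundary is the support of its perimeter measure. For a smooth function $h$, an {\em $h$-minimizer} in an open set is a set $E$ that minimizes $\Per(E)-\int_Eh$ under compact perturbations there. We use the standard compactness and regularity theory~\cite{ma,mm}. In particular, limits of minimizers are minimizers, their boundaries converge locally in Hausdorff distance, and the convergence is smooth near regular points of the limit. A boundary point is regular if some tangent cone there is a half-space, and the singular set has codimension at least seven in the boundary. We also need the following four statements.

\begin{enumerate}[(F1)]
\item Let $E$ be a $1$-minimizer near $P\in\partial E$, and let $K$ be a smooth open set with $P\in\partial K$. If $K\subset E$ near $P$, then $H_{\partial K}(P)\ge1$. If $E\subset K$ near $P$, then $H_{\partial K}(P)\le1$. In either case, if $H_{\partial K}\equiv1$ then $E=K$ near $P$. Indeed, the tangent cones of $E$ at $P$ are half-spaces, so the classical maximum principle applies.

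\item Let $K$ be smooth, and let $B$ be a ball so small that $\partial K$ is a graph in a cylinder containing $B$. Suppose $\sup H_{\partial K}\le\inf h$ in this cylinder. If $K- E\Subset B$, then replacing $E$ by $E\cup K$ does not increase $\Per(E)-\int_Eh$. The same holds for $E\cap K$ if $\inf H_{\partial K}\ge\sup h$ and $E- K\Subset B$. To see this, extend the normal of the graph by translation and use the divergence theorem.

\item (Tamanini~\cite{ta}.) Suppose $E\subset\R^3$ satisfies $\Per(E;B_s)\le \Per(E';B_s)+Cs^3$ for all perturbations $E'$ in balls $B_s$ of a unit ball. If $E$ agrees with a half-space outside a sufficiently thin slab around its boundary plane, then in the concentric ball of half the radius, $\partial E$ is a graph over this plane. The $C^{1,1/4}$ norm of the graph tends to zero with the width of the slab.

\item (\cite{ge,mm}.) If $F$ is locally bounded on an open set $G\subset\R^n$ and $\{z<F\}$ is a $1$-minimizer in $G\times\R$, then $F$ is smooth.
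\end{enumerate}

\section{The interior problem.}\label{sec:int}

We begin with a family of barriers. Put $\kappa=(1+1/\nu)^{1/2}$.

\begin{lemma}\label{barrier}
Let $0<\sigma\le\nu^{2/3}$ and $\nu^{-2}\le A\le9$, with $Aj(\kappa\sigma)\le\nu^{-2}$, and set
\[
U=U_{\sigma,A}=(\sigma/r)^\nu+Aj(\kappa r).
\]
In $\{r\le\nu+1\}$ the boundary of $\Omega(U)$ is smooth and has $H<1$. Furthermore, $U(\nu)>\frac35A\ve$.
\end{lemma}

\begin{proof}
Smoothness holds because $U'<0$. Since $\kappa\nu\le\nu+\frac12$ and $|j'|\le j$, we have $U(\nu)\ge Ae^{-1/2}\ve>\frac35A\ve$.

Call the two summands $U_1$ and $U_2$, so that
\[
LU=(1-\nu^2/r^2)U_1-U_2/\nu .
\]
By~\eqref{eq} we must show that $LU<N(U)$ where $U\le1$. At such points $r>\sigma$, so $U_2\le\nu^{-2}$ and $U''\ge-1$. Since $W\ge2\sqrt{1-U}\ge2-U-U^2$,
\[
N(U)\ge-U^2-3(U')^2/W^2 .
\]

If $U\ge1/8$, then $U_1\ge1/9$ and so $r\le2\nu^{2/3}$. Hence $LU<-4\le N(U)$.

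If $U<1/8$, then $W^2\ge3$ and
\[
-N(U)\le U^2+(U')^2\le\tfrac14(1+\nu^2/r^2)U_1+5U_2^2 .
\]
Therefore
\[
LU-N(U)\le\Big(\frac54-\frac{3\nu^2}{4r^2}\Big)U_1-\frac{U_2}{2\nu}.
\]
The right side is negative for $r\le\nu/2$. It is also negative for $r\ge\nu/2$, because there $U_1\le(2\nu^{-1/3})^\nu$ while $U_2\ge c\nu^{-2}(2/e)^\nu$.
\end{proof}

By Lemma~\ref{bessel}, the values $\sigma=\nu^{2/3}$ and $A=9$ are allowed. Let $U_0$ be the corresponding function on $(0,\nu]$, extended by the constant $U_0(\nu)$ for $r\ge\nu$. Put $O=\Omega(U_0)$ and $T=\{r<\nu\}$. Note that
\begin{equation}\label{U0}
U_0(\nu)>5\ve,\qquad U_0\le10j\ \text{ on }[\nu/4,\nu].
\end{equation}

Let $g\colon\R\to[0,5\ve]$ be continuous and nondecreasing, and let
\[
\Gamma_g=\{r=\nu,\ \rho^2=1-g(z)\}.
\]
Let $\ell\ge1/\ve$ be an integer that is large depending on $\nu$. Define
\[
T_\ell=T\cap\{|z|<\ell\},\qquad h_\ell(z)=1-(z+\ell)/\ell^2 .
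\]
A set $E$ is {\em admissible} if $O\subset E\subset Z$ and, outside $T_\ell$, it agrees with $Z$ for $z<-\ell$, with $\Omega(g)$ for $|z|<\ell$, and with $O$ for $z>\ell$. We minimize
\[
\Per(E;\ov{T_\ell})-\int_{E\cap T_\ell}h_\ell
\]
over admissible sets. The slope of $h_\ell$ serves only to give uniqueness, and it disappears as $\ell\to\infty$.

\begin{proposition}\label{interior}
This problem has a unique minimizer $E=E(g,\ell)$, and:
\begin{enumerate}[1.]
\item $E$ is $O(2)\times O(q)$-invariant, and $E-te_z\subset E$ for $t>0$. It depends continuously in $L^1(T_\ell)$ on $g\in C^0[-\ell,\ell]$.
\item $E$ is an $h_\ell$-minimizer, without constraints, in a ball about each $P\in\ov T-\Gamma_g$ with $|z(P)|\le\ell-1$. The radius depends only on $\nu$ and on the distance from $P$ to $\partial T$ (if $P\in T$) or to $\Gamma_g$ (if $P\in\partial T$).
\item In the region $\nu/2-2\le r\le\nu-\frac14$, $|z|\le\ell-1$, we have $E=\Omega(u_E)$ for a smooth function $u_E$. If the norm is taken over the squares with $|i|\le\ell-3$, then
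\[
\|u_E\|_{2,r}\le Cj(r)\qquad\text{for }\ \nu/2-1\le r\le\nu-\tfrac32 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Minimizers exist by the direct method. Let $E,E'$ be two of them and put $E_t=E'-te_z$ for $t>0$. The obstacles do not depend on $z$ and the exterior data are monotone. Hence $E\cup E_t$ is admissible, and $E\cap E_t$ is admissible for the translated problem solved by $E_t$. Add the two minimality inequalities and use
\[
\Per(E\cup E_t)+\Per(E\cap E_t)\le\Per(E)+\Per(E_t).
\]
The result is
\[
0\ge\int_{E_t- E}\big(h_\ell(z)-h_\ell(z+t)\big)=t\ell^{-2}|E_t- E| .
\]
So $E'-te_z\subset E$ for all $t>0$. This gives uniqueness and monotonicity, and uniqueness gives invariance. Changing $g$ alters only the boundary term of the functional, and does so uniformly over competitors. Continuity therefore follows from compactness and uniqueness. This proves item~1.

In $T_\ell$ we have $1-2/\ell\le h_\ell\le1$. By Lemma~\ref{barrier} and (F2), replacing a competitor $E'$ in a small ball of $T_\ell$ by $(E'\cup O)\cap Z$ does not increase the functional. This proves item~2 for $P\in T$.

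Near a point $P\in\partial T-\Gamma_g$, the constraints are either $E\subset T\cap Z$ or $E\supset O\cup\{r>\nu\}$. The boundaries of $T$ and $\{r>\nu\}$ have mean curvature $\pm(2\nu+1)/\nu$. So (F2) removes these constraints as well.

For item~3, regard $E$ as a subset of $(\rho,r,z)$-space. It minimizes a functional with weight $\rho r^{2\nu+1}$, whose logarithm is uniformly Lipschitz for $r\ge\nu/4$ and $\rho\ge1/2$. In this region the two obstacles are graphs of uniformly bounded curvature. Hence $E$ satisfies the inequality in (F3) with a constant independent of $\nu$. By~\eqref{U0}, $\partial E$ lies in the slab $|\rho-1|\le e^{-c\nu}$. So (F3), applied on balls of a fixed small radius, gives a function $u_E$ with small $C^{1,1/4}$ norm and $0\le u_E\le10j$.

By item~2, $u_E$ is a weak solution of $H=h_\ell$. By~\eqref{eq} and Schauder estimates, it is smooth and its $C^{3,1/2}$ norm on $Q_{r,i}$ is at most $Cj(r)$. Its derivative $\partial_zu_E$ is nonnegative and solves the linearized equation with right side $O(\ell^{-2})$. Thus
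\[
\|\partial_zu_E\|_{C^{2,1/2}(Q_{r,i})}\le C\int_{Q'_{r,i}}\partial_zu_E\,dr\,dz+C\ell^{-2},
\]
where $Q'_{r,i}$ is a slightly larger square. Summing over $i$ and integrating in $z$ gives the bound $Cj(r)+C/\ell\le Cj(r)$.
\end{proof}

\section{The exterior problem.}\label{sec:ext}

We need two linear estimates whose constants grow at most polynomially in $\nu$. They use the real fundamental solution of $L$ on $\R^{q}\times\R$,
\[
\Phi(X)=\tfrac14(2\pi|X|)^{-\nu-1/2}\,Y_{\nu+1/2}(|X|).
\]

\begin{lemma}\label{green}
Suppose $f$ vanishes for $r\le\nu/2$ and for large $|z|$, and that
\[
[f]:=\sup_r r^5\|f\|_{0,r}/\omega(r)<\infty .
\]
Then $v=\Phi*f$ solves $Lv=f$, and $v(\nu,z)\to0$ as $|z|\to\infty$. Moreover
\[
\sup_z|v|+\int|v_z|\,dz\le C(1+r)^{3/2}\omega(r)[f]\qquad\text{for }r>0,
\]
and $\|v\|_{2,r}\le Cr^2\omega(r)[f]$ for $r\ge\nu-3$.
\end{lemma}

\begin{proof}
We have
\[
v(r,z)=\iint k(r,s,z-z')f(s,z')s^{2\nu+1}\,ds\,dz',\qquad k(r,s,z)=\int_{\mathbb S^{q-1}}\Phi(re_1-s\theta,z)\,d\theta .
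\]
We claim that for $s\ge\nu/2$,
\begin{equation}\label{kernel}
\int|k(r,s,z)|\,dz\le C(r+s)^{3/2}(rs)^{-\nu}.
\end{equation}

Let $a=\min\{r,s\}$, $b=\max\{r,s\}$ and $\lambda=|1-\xi^2|^{1/2}$. The Fourier transform of $k$ in $z$ is the radial Green's function of $\Delta_y+1-\xi^2$, namely
\[
(rs)^{-\nu}\cdot
\begin{cases}
\frac\pi2J_\nu(\lambda a)Y_\nu(\lambda b),&|\xi|<1,\\
-I_\nu(\lambda a)K_\nu(\lambda b),&|\xi|>1.
\end{cases}
\]
By Lemma~\ref{bessel} its $L^2$ norm in $\xi$ is at most $C(rs)^{-\nu}$. Plancherel's theorem and the Cauchy--Schwarz inequality now bound the integral over $|z|\le(r+s)^3$ as in~\eqref{kernel}.

For $|z|\ge(r+s)^3$, Lemma~\ref{bessel} gives $|k|\le C|z|^{-\nu-1/2}$, because the volumes of the unit spheres are bounded. This range contributes at most $C(r+s)^{3/2-3\nu}$, and~\eqref{kernel} follows.

Since $(rs)^{-\nu}s^{2\nu+1}\omega(s)=s\,\omega(r)$, we obtain
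\[
\sup_z|v|+\int|v_z|\,dz\le C\omega(r)[f]\int_{\nu/2}^\infty(r+s)^{3/2}s^{-4}\,ds .
\]
This is the first estimate. The second follows by applying Schauder estimates to $v$ and $v_z$ on each square, with the $L^1$ norm of $v_z$ on the right, and summing over $i$. The decay in $z$ follows from~\eqref{kernel} by dominated convergence.
\end{proof}

\begin{lemma}\label{wave}
Let $b\colon\R\to\R$ be bounded, with $b'\in L^1$ and with Fourier transform supported in $[-1/\nu,1/\nu]$. There is a solution $w_b$ of $Lw_b=0$ on $\R^q\times\R$, linear in $b$, such that $w_b(\nu,\cdot)=b$ and
\[
\sup_z|w_b|+\int|\partial_zw_b|\,dz\le C(\nu+r)\,\omega(r)\big(\|b\|_\infty+\|b'\|_{L^1}\big).
\]
The same bound holds for $\|w_b\|_{2,r}$ when $r\ge\nu-3$.
\end{lemma}

\begin{proof}
Fix a cutoff $\vartheta$ that equals $1$ on $[-1,1]$ and is supported in $(-2,2)$. Let $w_b(r,\cdot)=p_r*b$, where
\[
\wh p_r(\xi)=\vartheta(\nu\xi)\frac{j(\lambda r)}{j(\lambda\nu)}
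=\omega(r)\,\vartheta(\nu\xi)\frac{J_\nu(\lambda r)}{J_\nu(\lambda\nu)},\qquad\lambda=\sqrt{1-\xi^2}.
\]
On the support, $\lambda\nu\in[\nu-1,\nu]$ and $|d\lambda/d\xi|\le C/\nu$. Lemma~\ref{bessel} gives
\[
|\wh p_r|\le C\nu^{1/3}\omega(r),\qquad |\partial_\xi\wh p_r|\le C\nu^{4/3}(1+r/\nu^2)\,\omega(r).
\]
Hence $\|p_r\|_{L^1}\le C\|\wh p_r\|_{L^2}^{1/2}\|\partial_\xi\wh p_r\|_{L^2}^{1/2}\le C(\nu+r)\omega(r)$. Schauder estimates finish the proof as before.
\end{proof}

\section{Matching the two solutions.}\label{sec:match}

Fix a Schwartz function $\beta\ge0$ of integral one that is positive on $[-1,1]$ and whose Fourier transform is supported in $[-1,1]$. For instance, normalize the square of the inverse Fourier transform of an even nonnegative bump function supported in $[-\frac12,\frac12]$. Put
\[
\beta_\nu(z)=\nu^{-1}\beta(z/\nu),\qquad B(z)=\int_{-\infty}^z\beta_\nu ,
\]
and fix $C_0$ with $C_0\beta\ge1$ on $[-1,1]$.

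Let $\cK$ be the set of functions $u$ on $[\nu-3,\infty)\times\R$ such that
\begin{equation}\label{K1}
\|u\|_{2,r}\le\ve r^2\omega(r)\qquad\text{for }r\ge\nu-3,
\end{equation}
and such that $g=u(\nu,\cdot)$ is nonnegative, nondecreasing and satisfies
\begin{equation}\label{K2}
|g-4\ve B|\le\nu^{-3}\ve .
\end{equation}
This set is convex and is compact in the topology of $C^2_{\rm loc}$. It contains $w_{4\ve B}$ by Lemma~\ref{wave}. Note that~\eqref{K1} gives $\|u\|_{2,r}\le C\nu^2\ve$, which is exponentially small.

Fix cutoff functions $\chi(r)$ and $\zeta(r)$ with uniformly bounded derivatives such that
\[
\chi=\begin{cases}0,&r\le\nu/2,\\1,&r\ge\nu/2+1,\end{cases}
\qquad
\zeta=\begin{cases}1,&r\le\nu-3,\\0,&r\ge\nu-2.\end{cases}
\]
Given $u\in\cK$ and an interior solution $E$, define
\[
\wh u=\zeta u_E+(1-\zeta)u,\qquad S(u,E)=\chi N(\wh u)+L(\chi u_E)-\chi Lu_E .
\]
Here the difference $L(\chi u_E)-\chi Lu_E$ is understood to be zero outside $\nu/2\le r\le\nu/2+1$.

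\begin{proposition}\label{fixed}
There exist a function $u$ on $\R^q\times\R$ and an $O(2)\times O(q)$-invariant set $E$ with the following properties, where $g=u(\nu,\cdot)$.
\begin{enumerate}[1.]
\item $u$ is bounded and its restriction to $r\ge\nu-3$ belongs to $\cK$.
\item $O\subset E\subset Z$, and $E-te_z\subset E$ for $t>0$.
\item $E$ is a $1$-minimizer in $(T\cap Z)-\ov O$, and in balls about the points of $T$ whose radii are independent of $z$.
\item For $\nu/2-1\le r\le\nu-\frac12$ we have $E=\Omega(u_E)$, where $Lu_E=N(u_E)$ and the derivatives of $u_E$ up to order two are at most $Cj(r)$.
\item $Lu=S(u,E)$.
\item The closure of $\partial E\cap T$ meets $\partial T$ only in $\Gamma_g$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a large $\ell$ and a cutoff $\eta_\ell(z)$ that equals $1$ for $|z|\le\ell-5$ and $0$ for $|z|\ge\ell-4$. We define a map from $\cK$ to itself.

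Given $u\in\cK$, put
\[
E=E(u(\nu,\cdot),\ell),\qquad f=\eta_\ell S(u,E),\qquad v=\Phi*f .
\]
We first show that
\begin{equation}\label{small}
[f]\le e^{-c\nu}\ve ,
\end{equation}
using~\eqref{quad}, \eqref{K1}, Proposition~\ref{interior} and Lemma~\ref{bessel}. There are three contributions to $r^5\|f\|_{0,r}/\omega(r)$.
\begin{itemize}
\item The terms containing derivatives of $\chi$ are bounded and are supported where $\omega\ge c2^\nu$. They contribute at most $C\nu^52^{-\nu}\le C\nu^5(e/4)^\nu\ve$.
\item The terms quadratic in $u_E$ contribute at most $C\nu^5j^2/\omega\le C\nu^5\ve\, j(\nu/2-1)\le e^{-\nu/20}\ve$.
\item The terms quadratic in $u$ contribute at most $C\sup_{r\ge\nu-4}\ve^2r^9\omega(r)\le C\nu^9\ve^2$.
\end{itemize}
This proves~\eqref{small}.

The function $v(\nu,\cdot)$ need not be monotone, and we correct this with low frequencies. Let
\[
a_i=\max_{[i,i+1]}|v_z(\nu,\cdot)|,\qquad
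b(z)=4\ve B(z)+C_0\nu\sum_ia_iB(z-i).
\]
By Lemma~\ref{green} and~\eqref{small}, $\sum a_i\le\|v\|_{2,\nu}\le e^{-c\nu}\ve$. The Fourier transform of $b$ is supported in $[-1/\nu,1/\nu]$. By the choice of $C_0$,
\[
b'\ge|v_z(\nu,\cdot)| .
\]
The image of $u$ is defined to be $u^*=w_b+v$.

The trace $u^*(\nu,\cdot)=b+v(\nu,\cdot)$ is nondecreasing and tends to $0$ as $z\to-\infty$, so it is nonnegative. It differs from $4\ve B$ by at most $e^{-c\nu}\ve$, so~\eqref{K2} holds. Lemmas~\ref{green} and~\ref{wave} give
\[
\|u^*\|_{2,r}\le\big(Cr+Ce^{-c\nu}r^2\big)\ve\,\omega(r)\le\ve r^2\omega(r).
\]
Thus $u^*\in\cK$.

To check continuity, let $u_k\to u$ in $\cK$. By Proposition~\ref{interior}, $f_k\to f$ locally uniformly. The functions $f_k$ and $\partial_zf_k$ are supported in $|z|\le\ell$ and are dominated by a fixed multiple of $r^{-5}\omega(r)$. By~\eqref{kernel}, dominated convergence and interior estimates, $v_k\to v$ in $C^2_{\rm loc}$, and the tails of the series $\sum a_i$ are small uniformly in $k$. Hence $b_k\to b$ uniformly and $u_k^*\to u^*$.

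The Schauder--Tychonoff theorem now gives a fixed point $u_\ell=w_b+v$. It is defined for all $r\ge0$ and solves $Lu_\ell=\eta_\ell S(u_\ell,E_\ell)$, where $E_\ell$ is its interior solution. In $T$ the two lemmas bound $|u_\ell|$ by $r^{-\nu}$ times a constant that depends only on $\nu$. This function is locally integrable on $\R^q$, so interior estimates bound $u_\ell$ in $T$ uniformly in $\ell$.

Let $\ell\to\infty$ along a subsequence for which $u_\ell$ and $E_\ell$ converge locally. Items~1--5 follow from Proposition~\ref{interior} and the compactness of minimizers.

Near a point $P\in\partial T-\Gamma_g$, the limit $E$ is a $1$-minimizer by item~2 of Proposition~\ref{interior}. There it is either contained in $T$ or contains $\{r>\nu\}$. Since $(2\nu+1)/\nu>1$, (F1) gives $P\notin\partial E$. This proves item~6.
\end{proof}

We next show that the two solutions agree where they overlap.

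\begin{proposition}\label{match}
In the region $\nu-2<r<\nu$ we have $E=\Omega(u)$.
\end{proposition}

\begin{proof}
For $r\le\nu-1$ put $d=\chi u_E-u$. On the closure of $\partial E\cap\{\nu-2<r<\nu\}$ put $d=1-\rho^2-u(r,z)$. The two definitions agree where both apply. The function $d$ is bounded, and it vanishes at $r=\nu$ by item~6 of Proposition~\ref{fixed}.

Let $\Psi=j(\kappa r)\cosh(z/\nu)$. For $r\le\nu$ we have
\[
L\Psi\le-\Psi/(2\nu),
\]
and the first two derivatives of $\Psi$ in $(r,z)$ are at most $C\Psi$. Arguing by contradiction, suppose $m=\sup|d|/\Psi>0$. The supremum is attained at a point $P$ with $r(P)<\nu$. We treat the case $d(P)>0$; the other case is the same with the inequalities reversed.

Suppose $r(P)<\nu-1$. For $r\le\nu-3$, items~4 and~5 of Proposition~\ref{fixed} give $Ld=0$. For $\nu-3\le r\le\nu-1$ they give
\[
Ld=N(u_E)-N(\wh u),\qquad u_E-\wh u=(1-\zeta)d .
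\]
Thus $\widetilde Ld=0$ for a linear elliptic operator $\widetilde L$ whose coefficients differ from those of $L$ by $O(\nu^2\ve)$. In particular $\widetilde L\Psi<0$. But $d-m\Psi$ has a local maximum equal to zero at $P$. So $0=\widetilde Ld\le m\widetilde L\Psi<0$ there, which is impossible.

Suppose $r(P)\ge\nu-1$. Near $P$ we have $Lu=N(u)$, and $m\Psi(P)=d(P)=O(\nu^2\ve)$. Therefore, at $P$,
\[
L(u+m\Psi)-N(u+m\Psi)=mL\Psi+O(\nu^2\ve)\,m\Psi<0 .
\]
By~\eqref{eq}, $\partial\Omega(u+m\Psi)$ has $H<1$ at $P$. By the choice of $m$, and because $O\subset E$, the set $\Omega(u+m\Psi)$ lies in $E$ near $P$ and touches $\partial E$ at $P$. This contradicts (F1).

Hence $d\equiv0$. Since $O\subset E\subset Z$, the proposition follows.
\end{proof}

We now define
\[
M=(\partial E\cap T)\ \cup\ \{r>\nu-2,\ \rho^2=1-u(r,z)\}.
\]
This is a closed subset of $\R^{n+1}$. For $r>\nu-2$ we have $Lu=N(u)$, so there $M$ is smooth and has $H=1$. By~\eqref{K1} it has bounded second fundamental form in this region and satisfies item~1 of Theorem~\ref{structure}.

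\section{The regularity and topology of $M$.}\label{sec:top}

By monotonicity, the sets $(E-te_z)\cap T$ converge as $t\to\pm\infty$ to cylinders $S^\pm\times\R$, where $S^+\subset S^-\subset\R^2\times\{|y|<\nu\}$. These cylinders are $1$-minimizers in small balls, and they lie between $O$ and $Z$. For $\nu-2<r<\nu$, the boundary $\partial S^\pm$ is the graph of $u(r,\pm\infty)$. By~\eqref{K2},
\begin{equation}\label{limits}
g(-\infty)\le\nu^{-3}\ve,\qquad g(+\infty)\ge3\ve .
\end{equation}
The next lemma shows that $S^+$ has a tunnel and $S^-$ does not.

\begin{lemma}\label{leaves}
The hypersurfaces $\partial S^\pm$ are smooth, connected and disjoint, and
\[
S^-=\{\rho<\varphi_-(r)\},\qquad S^+=\{r>r_+,\ \rho<\varphi_+(r)\}.
\]
Here $\varphi_-\ge1/2$ on $[0,\nu)$, $0<r_+<\nu$, and $\varphi_+$ is strictly increasing with $\varphi_+(r_+)=0$.
\end{lemma}

\begin{proof}
Let $S$ be either set. In the region $\rho>0$, $0<r<\nu$ of the $(r,\rho)$-plane, $\partial S$ consists of properly embedded smooth curves contained in $\{\rho\le1\}$. Parameterize them by arc length, with $S$ on the right and with tangent $(\cos\alpha,\sin\alpha)$. The equation $H=1$ reads
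\[
\alpha'=\frac{\cos\alpha}{\rho}-\frac{(q-1)\sin\alpha}{r}-1,
\]
and it implies the flux identity
\begin{equation}\label{flux}
(r^{q-1}\rho\sin\alpha)'=r^{q-1}(1-\rho\cos\alpha).
\end{equation}
So the flux $r^{q-1}\rho\sin\alpha$ is strictly increasing along every curve other than the segment $\rho=1$. It tends to zero along any end that approaches the axes. Hence no curve is closed, and no curve has both ends on the axes. Exactly one end reaches $r=\nu$, and it is a terminal end. Thus there is only one curve. Unless it is the segment $\rho=1$, it has $0<\alpha<\pi$.

In fact $\alpha<\pi/2$. Indeed, $\alpha'\le-1$ wherever $\alpha\ge\pi/2$. If $\alpha\ge\pi/2$ at some point, then going backwards both $\alpha$ and $r$ increase, and the curve reaches $\rho=0$ after finite length. In terms of the arc length $s$ from that endpoint, $\rho\le s$ and so $\alpha'\le-c'/s$ near $s=0$, for some $c'>0$. This contradicts $\alpha<\pi$.

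The curve is therefore a graph $\rho=\varphi(r)$ over an interval $(r_0,\nu)$, where either $r_0=0$ or $\varphi(r_0)=0$. The function $\varphi$ is strictly increasing unless $\varphi\equiv1$.

Consider $S=S^+$, for which $\varphi\not\equiv1$, and suppose $r_0=0$. Put $\tau=1-\varphi$ and $\mu=\varphi\sin\alpha$. With derivatives now taken in $r$, \eqref{flux} gives
\[
(r^{q-1}\mu)'\ge r^{q-1}\tau,\qquad -\tau'=\tan\alpha\ge\mu .
\]
Since $j>0$ and $j'\le0$,
\[
\big(r^{q-1}(\mu j+\tau j')\big)'\ge r^{q-1}(\mu+\tau')j'\ge0 .
\]
Integrating from $0$, we find $\mu j+\tau j'\ge0$, and hence $(\tau/j)'\le0$. Therefore $\tau(\nu)\le j(\nu)=\ve$. Then $g(+\infty)=1-\varphi(\nu)^2\le2\ve$, contrary to~\eqref{limits}. So $r_+:=r_0>0$.

For $S=S^-$ we move the barriers of Lemma~\ref{barrier}, starting from $O\subset S^-\times\R$. First decrease $A$ from $9$ to $\nu^{-2}$, and then let $\sigma$ decrease to $0$. All these barriers are allowed. None of them can touch $\partial S^-\times\R$ at $r=\nu$, because $U_{\sigma,A}(\nu)>\frac35\nu^{-2}\ve>g(-\infty)$. None can touch it in $T$, by (F1). Hence $S^-$ contains $\{\rho^2<1-\nu^{-2}j(\kappa r)\}$. This gives $r_0=0$ and $\varphi_-\ge1/2$.

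Neither boundary passes through the origin. At any other point of an axis, a tangent cone is the product of a Euclidean factor with a rotationally invariant minimizing cone in $\R^3$ or $\R^{q+1}$, and so it is a half-space. Thus $\partial S^\pm$ are smooth. They are connected and distinct, so they are disjoint by (F1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}]
Let $G=S^--\ov{S^+}$. We first observe that $\partial E\cap T$ does not meet $\partial S^\pm\times\R$. Otherwise, by (F1) and connectedness, it would contain one of these two hypersurfaces. Proposition~\ref{match} would then make $g$ constant, contrary to~\eqref{limits}. So
\[
\partial E\cap T\subset G\times\R .
\]

By monotonicity, $E\cap(G\times\R)$ is the subgraph of a function $F\colon G\to[-\infty,\infty]$. The boundaries of $E-te_z$ converge locally in Hausdorff distance to $\partial S^\pm\times\R$ as $t\to\pm\infty$. Hence $F$ is locally bounded in $G$. Since $G\times\R\subset(T\cap Z)-\ov O$, item~3 of Proposition~\ref{fixed} and (F4) show that $F$ is smooth.

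Therefore $M$ is a smooth, properly embedded hypersurface with $H=1$, and $M\cap T$ is the graph of $F$. As $t\to\pm\infty$, the translates $M-te_z$ converge smoothly in $T$ to the smooth hypersurfaces $\partial S^\pm\times\R$. So the second fundamental form of $M$ is bounded in $\{r\le\nu-1\}$, and hence everywhere.

It remains to identify $G$. Stretch each disk $\{|x|<\varphi_-(|y|)\}$ radially onto $\R^2$, smoothly in $y$, by a map that is the identity near $x=0$ and near $\ov{S^+}$. This takes $G$ diffeomorphically onto
\[
\{r<\nu\}-\ov{S^+}=\{(x,y)\in\R^2\times\R^q:\ |y|<\psi(|x|)\},
\]
where $\psi$ is the inverse function of $\varphi_+$, extended by the constant $\nu$. The function $\psi$ is continuous and satisfies $\psi\ge r_+>0$. Stretching each ball $\{|y|<\psi(|x|)\}$ radially onto $\R^q$, we conclude that $G$ is diffeomorphic to $\R^2\times\R^q=\R^n$.

This proves Theorem~\ref{structure}. A properly embedded hypersurface is complete, so Theorem~\ref{main} holds as well.
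\end{proof}

The dimension enters our proof through~\eqref{small}, where an exponential gain in $\nu$ must absorb polynomial losses. The method therefore says nothing about low dimensions. By Theorem~\ref{main} and~\cite{mt}, the number in the next question is finite and at least three.

\begin{question}
What is the least $n$ for which $\R^n$ has a complete embedding in $\R^{n+1}$ with nonzero constant mean curvature? In particular, does $\R^3$ have such an embedding in $\R^4$?
\end{question}

\end{document}
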